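\documentclass{amsart}

\usepackage{enumerate, amsmath, amsfonts, amssymb, amsthm, url, hyperref, a4wide}

\title{Which nestohedra need large linear programs?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\set}[2]{\left\{ #1 \;\middle|\; #2 \right\}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\simplex}{\triangle}
\newcommand{\ground}{\mathsf{S}}
\newcommand{\building}{\mathsf{B}}
\newcommand{\nested}{\mathsf{N}}
\newcommand{\hyper}{\mathsf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
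\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\newcommand{\defn}[1]{\emph{#1}}

\begin{document}

\begin{abstract}
The extension complexity of a polytope is the least number of inequalities of a polyhedron that projects onto it. It depends on the coordinates of the polytope, so one may hope to make it small for a nestohedron by choosing a good realization. We show that this is possible for all graph associahedra, but impossible for an explicit building set on $N$ elements, formed by inconsistent systems of parity equations: \emph{every} polytope with the combinatorial type of its nestohedron has extension complexity~$2^{\Omega(N^{1/12})}$. The same argument gives a lower bound of this size for monotone linear programs computing an explicit monotone function, with no restriction on their coefficients or their margin. This solves a problem of M.~de~Oliveira Oliveira and P.~Pudl\'ak, and of P.~Hrube\v{s}.

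\medskip
\noindent
{\sc keywords.}
Building set, nested complex, nestohedron, removahedron, extension complexity, monotone linear program, nonnegative rank.
\end{abstract}

\maketitle

\section{Introduction}

The permutahedron in~$\R^N$ has $2^N-2$ facets, but M.~Goemans~\cite{Goemans} obtained it as a projection of a polytope with $O(N \log N)$ facets. The size of the smallest such description of a polytope is its \defn{extension complexity}. One can look for the same economy in the graph associahedra of M.~Carr and S.~Devadoss~\cite{CarrDevadoss}, and in the nestohedra of A.~Postnikov~\cite{Postnikov} and of E.-M.~Feichtner and B.~Sturmfels~\cite{FeichtnerSturmfels}. These polytopes are specified by a simplicial complex, the nested complex of a building set, and they have many realizations, for instance:
\begin{enumerate}[(i)]
\item as Minkowski sums of simplices with arbitrary positive weights~\cite{Postnikov, FeichtnerSturmfels};
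\item by inequalities with exponentially growing right hand sides~\cite{Devadoss, Pilaud};
\item as \defn{removahedra}, that is, by a subset of the facet inequalities of the permutahedron, when the building set is closed under intersection~\cite{Pilaud}.
\end{enumerate}
In the last case, V.~Pilaud~\cite{Pilaud} decomposed the removahedron into quadratically many simplices, so its extension complexity is at most cubic. This suggests asking whether a good choice of coordinates always gives a short description, at least if the building set is easy to describe.

In this note, we give a positive answer for all graphs and a negative answer in general. Our counterexample is a building set whose blocks are recognized by Gaussian elimination. The lower bound holds for all realizations of its nested complex, whatever their normal fan.

Exponential lower bounds on extension complexity were proved by S.~Fiorini, S.~Massar, S.~Pokutta, H.~R.~Tiwary and R.~de~Wolf~\cite{FMPTW}. Their argument depends only on vertex-facet incidences, but it gives at most a quadratic bound for nestohedra (Remark~\ref{rem:covering}). Analytic methods go further, for linear~\cite{Rothvoss, GJW, KMR} and recently for semidefinite programs~\cite{OpenAI, KothariLin}. However, they need a margin: a valid inequality must be violated by a definite amount at some fake point. A combinatorial type guarantees no such amount, since a face can be truncated by an arbitrarily shallow cut.

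This obstacle is known in complexity theory. M.~de~Oliveira Oliveira and P.~Pudl\'ak~\cite{OliveiraPudlak} introduced monotone linear programs with arbitrarily small margin, and showed that they simulate both monotone circuits and real monotone span programs. P.~Hrube\v{s}~\cite{Hrubes} studied this model under the name of monotone separation complexity and expressed it as a nonnegative rank. Both papers ask for a superpolynomial lower bound for an explicit function. As far as we know, only nonconstructive bounds were available, see~\cite{Hrubes} and the recent discussion in~\cite{Part}. Our proof provides an explicit one.

\section{Preliminaries}

\subsection{Building sets, nested complexes, and realizations}

We follow the conventions of~\cite{Pilaud}. Throughout, $\ground$ is a finite set and~$N := |\ground|$.

\begin{definition}
A (connected) \defn{building set} on~$\ground$ is a family~$\building$ of non-empty subsets of~$\ground$, called \defn{blocks}, which contains~$\ground$, the singletons, and the union of any two intersecting blocks. A family~$\nested \subseteq \building \ssm \{\ground\}$ is \defn{nested} if
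\begin{enumerate}[(N1)]
\item any two members of~$\nested$ are comparable or disjoint, and
\item no union of two or more pairwise disjoint members of~$\nested$ is a block.
\end{enumerate}
The nested families are the faces of the \defn{nested complex} of~$\building$.
\end{definition}

A polytope \defn{realizes} the nested complex if its facets can be labeled bijectively by~$\building \ssm \{\ground\}$ so that a set of facets has a common point exactly when its labels are nested. This holds in particular if its normal fan is the \defn{nested fan}, that is, the normal fan of the nestohedron~$\sum_{B \in \building} \simplex_B$, where~$\simplex_B := \conv\set{e_s}{s \in B}$.

\begin{example}
\label{exm:closure}
Let~$\hyper$ be a connected hypergraph on~$\ground$ containing all singletons. Its \defn{building closure} is the smallest building set containing~$\hyper$. If~$\hyper$ consists of the vertices and edges of a graph, the nestohedron is the graph associahedron. A building set closed under intersection is the building closure of at most~$\binom{N+1}{2}$ sets, namely the smallest blocks containing~$\{s,t\}$ for~$s,t \in \ground$.
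\end{example}

The next building set is the subject of this note.

\begin{example}
\label{exm:parity}
For~$v \ge 3$, let~$\ground_v$ be the set of the $N = 2\binom{v}{3}$ equations
\[
\xi_r + \xi_s + \xi_t = \delta \qquad (1 \le r < s < t \le v, \quad \delta \in \F_2)
\]
in $v$ unknowns over~$\F_2$. Denote by~$\cC_v$ the family of consistent subsets of~$\ground_v$, and by~$\cA_v$ that of inconsistent ones. The \defn{parity building set}~$\building_v$ consists of the singletons and the members of~$\cA_v$. It is a building set because~$\cA_v$ contains~$\ground_v$ and is closed under taking supersets. By~(N2),
\begin{equation}
\label{eq:nerve}
\set{\{e\}}{e \in C} \text{ is nested} \quad\iff\quad C \in \cC_v .
\end{equation}
\end{example}

\subsection{Extensions and monotone linear programs}

\begin{definition}
The \defn{extension complexity}~$\xc(P)$ of a polytope~$P$ is the least~$K$ such that~$P$ is an affine image of a polyhedron defined by $K$ inequalities and any number of equations.
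\end{definition}

We use the easy direction of the factorization theorem of M.~Yannakakis~\cite{Yannakakis}.

\begin{lemma}
\label{lem:Yannakakis}
If~$K = \xc(P)$, there are functions~$b_1, \dots, b_K : P \to \R_{\ge 0}$ such that, for any affine function~$\ell$, the function~$\ell - \min_P \ell$ on~$P$ is a nonnegative combination of~$b_1, \dots, b_K$.
\end{lemma}

\begin{proof}
Fix a preimage of each~$p \in P$ in the polyhedron, let~$b_k(p)$ be the slack of the $k$th inequality at this preimage, and apply linear programming duality.
\end{proof}

\begin{remark}
\label{rem:covering}
The usual combinatorial lower bound on~$\xc(P)$ is the number of rectangles needed to cover the non-incident facet-vertex pairs. For a nestohedron, it is less than~$N^2$. Indeed, let~$\nested$ be a maximal nested family, and let~$D(r)$ be the smallest member of~$\nested \cup \{\ground\}$ containing~$r$. By~(N2), a block~$B \ne \ground$ lies outside~$\nested$ if and only if~$s \in D(r)$ for some~$r \in B$ and~$s \notin B$. This gives one rectangle for each pair~$(r,s)$.
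\end{remark}

Up to duality, the following are the weak monotone linear programming gates of~\cite{OliveiraPudlak}. We write~$\one_A$ for the characteristic vector of~$A \subseteq \ground$.

\begin{definition}
\label{def:MLP}
A \defn{monotone linear program} is a function~$\varphi : \{0,1\}^\ground \to \R$ of the form
\[
\varphi(u) = \max \set{c^\top \omega}{L\omega \le b + Mu} \qquad\text{or}\qquad \varphi(u) = \min \set{c^\top \omega}{L\omega \ge b + Mu},
\]
where all data are real and the matrix~$M$ is nonnegative. Its \defn{size} is the number of rows of~$L$. It \defn{separates} a family~$\cA$ from a family~$\cC$ if~$\varphi(\one_A) > \varphi(\one_C)$ for all~$A \in \cA$ and~$C \in \cC$.
\end{definition}

\subsection{Results}

In all statements below, $v$ is larger than a suitable absolute constant.

\begin{theorem}
\label{theo:main}
Any polytope~$P$ realizing the nested complex of the parity building set~$\building_v$ satisfies
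\[
\xc(P) \ge 2^{v^{1/4}/200} = 2^{\Omega(N^{1/12})}.
\]
More generally, this holds for any polytope~$P$ with faces~$(P_e)_{e \in \ground_v}$ such that~$\bigcap_{e \in C} P_e \ne \varnothing$ if and only if~$C$ is consistent.
\end{theorem}

In particular, the bound holds for the Minkowski sums of~\cite{Postnikov} with any positive weights, and for the skew removahedra of~\cite{Pilaud}. We deduce it from the following statement on matrices, which makes no assumption on the magnitude of their entries.

\begin{theorem}
\label{theo:identity}
Consider functions~$a_1, \dots, a_K : \cA_v \to \R_{\ge 0}$ and~$b_1, \dots, b_K : \cC_v \to \R_{\ge 0}$, with~$a_1$ and~$b_1$ everywhere positive, and real matrices~$(U_e)_{e \in \ground_v}$ indexed by~$\cA_v \times \cC_v$. If
\begin{equation}
\label{eq:identity}
\sum_{k = 1}^K a_k(A) \, b_k(C) = \sum_{e \in A \ssm C} U_e(A,C) \qquad \text{for all } A \in \cA_v \text{ and } C \in \cC_v,
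\end{equation}
then~$K + \sum_e \rk U_e > 2^{v^{1/4}/160}$.
\end{theorem}

Theorem~\ref{theo:identity} also solves the problem of~\cite{OliveiraPudlak, Hrubes}, for a function computable in polynomial time. Recall that the \defn{nonnegative rank} of a matrix is the least number of nonnegative rank one matrices that add up to it.

\begin{corollary}
\label{coro:MLP}
The following quantities are at least~$2^{v^{1/4}/200}$:
\begin{enumerate}[(i)]
\item the size of any monotone linear program separating~$\cA_v$ from~$\cC_v$;
\item the nonnegative rank of the matrix~$\big( |A \ssm C| - \varepsilon \big)_{A \in \cA_v, C \in \cC_v}$, for any~$0 < \varepsilon \le 1$.
\end{enumerate}
\end{corollary}

The point of~(ii) is that~$\varepsilon$ may tend to zero arbitrarily fast with~$v$. For~$\varepsilon = 1$, matrices of this type were treated in~\cite{GJW}. For the same function, bounds of the form~$2^{v^{\Omega(1)}}$ were known, by two different methods, for monotone circuits~\cite{GGKS, GKRS} and for real monotone span programs~\cite{PitassiRobere}. The latter correspond to the case~$K = 1$ of Theorem~\ref{theo:identity}.

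Another consequence does not mention extensions at all. Observe that~$\cC_v$ is a simplicial complex on~$N$ vertices. It is an induced subcomplex of its Bier sphere, a simplicial sphere with at most~$2N$ vertices~\cite[Section~5.6]{Matousek}. Polytopal spheres behave very differently.

\begin{corollary}
\label{coro:induced}
If~$\cC_v$ is an induced subcomplex of the boundary of a simplicial polytope, of any dimension, then this polytope has at least~$2^{v^{1/4}/200}$ vertices. In particular, the Bier sphere of~$\cC_v$ is not polytopal.
\end{corollary}

These statements are proved in Section~\ref{sec:lower}. In Section~\ref{sec:walks}, we show that the blocks of a hard building set cannot be generated by few sets.

\begin{theorem}
\label{theo:upper}
The nested fan of the building closure of a hypergraph~$\hyper$ as in Example~\ref{exm:closure} is the normal fan of a polytope~$P$ with~$\xc(P) \le N^2 \sum_{H \in \hyper} (|H|+1)$. In particular, every graph associahedron has a realization of extension complexity~$O(N^4)$.
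\end{theorem}

We have not optimized the exponents. Our lower bounds do not cover semidefinite extensions, nor the circuits with strong gates that are also considered in~\cite{OliveiraPudlak}.

\section{Counting nonnegative terms}
\label{sec:lower}

The plan is to test~\eqref{eq:identity} against a signed measure which pretends that some inconsistent system is contained in a consistent one. Such a test is almost zero on the right hand side, and almost nonnegative on each term of the left hand side. The difficulty is that the errors can be far larger than the term~$a_1b_1$. Two lemmas overcome it:
\begin{enumerate}[(i)]
\item Lemma~\ref{lem:null} bounds the error on the right hand side by the norm of the whole sum, however large its individual terms are;
\item Lemma~\ref{lem:rows} rescales the rows so that the left hand side splits, with no remainder, into pieces that either test positively or can be moved to the right hand side.
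\end{enumerate}

We fix the following parameters. Let~$n$ be the largest multiple of~$3$ with~$n^4 \le v$, and set
\[
m := n^3 \qquad\text{and}\qquad d := \lfloor n/150 \rfloor .
\]
For large~$v$, we have~$d \ge v^{1/4}/160$. Expectations are uniform unless a distribution is indicated.

\subsection{A locally consistent system}

The material of this subsection is classical. We use Tseitin's system with the signed measure of D.~Grigoriev~\cite{Grigoriev}, and compose it with pointers as in~\cite{RazMcKenzie, GoosPitassi}.

By~\cite{Bollobas}, for large~$n$ there is a simple cubic graph with vertex set~$V$ and edge set~$[n]$ such that
\[
|\partial W| \ge |W|/6 \qquad \text{for all } W \subseteq V \text{ with } |W| \le |V|/2,
\]
where~$\partial W$ is the set of edges with exactly one endpoint in~$W$. This graph is connected and~${|V| = 2n/3}$. Fix~$w_0 \in V$, and set~$\sigma(W) := -1$ if~$w_0 \in W$ and~$\sigma(W) := 1$ otherwise. For~$z \in \{\pm 1\}^n$ and~$J \subseteq [n]$, let~$\chi_J(z) := \prod_{i \in J} z_i$. The \defn{equation at}~$w \in V$ is
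\[
\chi_{\partial \{w\}}(z) = \sigma(\{w\}).
\]
These equations have no common solution, as their product reads~$1 = -1$. We define
\[
\mu(z) := \sum_{W \subseteq V, \; |W| < |V|/2} \sigma(W) \, \chi_{\partial W}(z).
\]
For~$I \subseteq [n]$, the \defn{marginal}~$\mu_I$ is the average of~$\mu$ over the coordinates outside~$I$. We regard it as a function either of~$z$ or of its restriction~$z_I$.

\begin{lemma}
\label{lem:mu}
The coefficients of~$\mu$ in the basis~$(\chi_J)$ belong to~$\{-1,0,1\}$, and~$\E \, \mu = 1$. Moreover,
\begin{enumerate}[(i)]
\item if~$|I| \le 4d$, then~$\mu_I$ takes nonnegative integer values;
\item if~$z$ violates the equation at~$w$, then~$\mu_{\partial\{w\}}(z) = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By connectivity, $\partial W$ determines~$W$ up to complement, which gives the first sentence. Assume that~$|I| \le 4d < n/36$, and let~$G_I$ be the family of all~$W$ with~$|W| < |V|/2$ and~$\partial W \subseteq I$. Its members have size at most~$6|I| < |V|/4$, so~$G_I$ is a group under symmetric difference. For fixed~$z$, the map~$W \mapsto \sigma(W) \chi_{\partial W}(z)$ is a character of~$G_I$, and~$\mu_I(z)$ is the sum of its values. This sum is~$|G_I|$ if the character is trivial, and~$0$ otherwise. In the situation of~(ii), the character takes the value~$-1$ at~$\{w\}$.
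\end{proof}

We now replace each edge~$i \in [n]$ by $m$ unknowns~$\xi_{i,1}, \dots, \xi_{i,m}$, which is possible since~$nm \le v$. The \defn{rows} and \defn{columns} of our matrices will be indexed by
\[
X := [m]^n \qquad\text{and}\qquad Y := \{\pm 1\}^{[n] \times [m]}.
\]
For~$x \in X$ and~$y \in Y$, let~$y_x := (y_{i,x_i})_{i \in [n]} \in \{\pm 1\}^n$. Similarly, for~$I \subseteq [n]$ and~$\alpha \in [m]^I$, let~${y_\alpha := (y_{i,\alpha_i})_{i \in I}}$.

A row~$x$ defines the inconsistent system~$A_x \in \cA_v$ which requires, for each~$w \in V$, that~$\sum_{i \in \partial\{w\}} \xi_{i,x_i}$ be~$1$ if~$w = w_0$ and~$0$ otherwise. A column~$y$ defines an assignment by~$(-1)^{\xi_{i,j}} = y_{i,j}$, the unused unknowns being zero. Let~$C_y \in \cC_v$ be the set of all equations that this assignment satisfies. The equation of~$A_x$ attached to~$w$ lies outside~$C_y$ exactly when~$y_x$ violates the equation at~$w$. Our test on a matrix~$F \in \R^{X \times Y}$ is
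\[
\Lambda(F) := \E_{x,y} \big[ \mu(y_x) \, F(x,y) \big].
\]

\subsection{Null terms}

\begin{definition}
A \defn{null term} is a matrix~$\big(a(x) \, b(y)\big)_{x,y}$, with~$a$ and~$b$ real valued, for which there is a set~$I \subseteq [n]$ with~$|I| \le d$ such that~$\mu_I(y_x) = 0$ whenever~$a(x) \, b(y) \ne 0$.
\end{definition}

A null term remains null when its rows and columns are multiplied by arbitrary real numbers. The rank computation in the next proof comes from the work of T.~Pitassi and R.~Robere~\cite{PitassiRobere} on the rank measure of A.~Razborov~\cite{Razborov}. We combine it with Bessel's inequality.

\begin{lemma}
\label{lem:null}
If~$F$ is a sum of $R$ null terms, then
\[
\Lambda(F)^2 \le 8^n \, R \, m^{-3d} \; \E_{x,y} \big[ F(x,y)^2 \big].
\]
\end{lemma}

\begin{proof}
For~$|I| \le d$, let~$g_I(z)$ be~$\mu(z)$ if~$\mu_I(z) = 0$, and~$0$ otherwise. Let~$|J| \le 3d$. The marginal~$\mu_{I \cup J}$ is nonnegative and averages to~$\mu_I$, so it vanishes wherever~$\mu_I$ does. Hence
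\[
\E [ g_I \chi_J ] = \E \big[ \mu_{I \cup J} \, \one_{\mu_I = 0} \, \chi_J \big] = 0.
\]
It follows that~$g_I \chi_{[n]}$ is a linear combination of characters~$\chi_J$ with~$|J| < n-3d$. The row~$x$ of the matrix~$\big(\chi_J(y_x)\big)_{x,y}$ depends only on~$x_J$, so this matrix has rank at most~$m^{|J|}$. Therefore the matrix~$\big( (g_I \chi_{[n]})(y_x) \big)_{x,y}$ has rank at most~$2^n m^{n-3d}$.

Now define
\[
H(x,y) := \chi_{[n]}(y_x) \qquad\text{and}\qquad G(x,y) := \mu(y_x) \, H(x,y) \, F(x,y).
\]
A null term~$a(x) \, b(y)$ of~$F$ with set~$I$ contributes~$a(x) \, (g_I \chi_{[n]})(y_x) \, b(y)$ to~$G$. Since scaling rows and columns does not increase the rank, we get~$\rk G \le R \, 2^n m^{n-3d}$.

Equip~$\R^Y$ with the scalar product~$\langle f, f' \rangle := \E_y [ f(y) f'(y) ]$. The rows~$H_x$ of~$H$ are distinct monomials in~$y$, so they are orthonormal. Let~$\Pi$ be the orthogonal projection onto the span of the rows~$G_x$ of~$G$. Bessel's inequality, applied to each vector of an orthonormal basis of this span, gives~$\sum_x \|\Pi H_x\|^2 \le \rk G$. As~$H(x,y)^2 = 1$, we have~$\Lambda(F) = \E_x \langle G_x, H_x \rangle = \E_x \langle G_x, \Pi H_x \rangle$, and thus
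\[
\Lambda(F)^2 \le \E_x \|G_x\|^2 \cdot \E_x \|\Pi H_x\|^2 \le \E_{x,y} \big[ G(x,y)^2 \big] \cdot \frac{\rk G}{m^n}.
\]
We conclude using~$|\mu| \le 2^n$.
\end{proof}

\subsection{Rescaling the rows}

A \defn{core} is an element~$\alpha \in [m]^I$, for some~$I \subseteq [n]$ with~$|I| \le d$. There are at most~$2^n m^d$ cores.

\begin{definition}
A probability distribution~$\nu$ on~$X$ is \defn{spread with core}~$\alpha \in [m]^I$ if~$\nu(x_I = \alpha) = 1$ and
\[
\nu(x_J = \beta) \le (2/m)^{|J|} \qquad \text{for all } J \subseteq [n] \ssm I \text{ and } \beta \in [m]^J.
\]
We denote by~$\cK \subseteq \R^X$ the convex cone generated by all spread distributions.
\end{definition}

The spread distributions with a given core form a polytope. Hence~$\cK$ is closed, and each element of~$\cK$ is a nonnegative combination of spread distributions with pairwise distinct cores. The following observation is standard, see~\cite{GLMWZ, GPW}.

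\begin{lemma}
\label{lem:dense}
Any set~$Z \subseteq X$ with~$|Z| \ge 2^{-d} |X|$ contains the support of a spread distribution.
\end{lemma}

\begin{proof}
Let~$\nu$ be uniform on~$Z$. Choose an inclusion maximal~$I \subseteq [n]$ such that~$\nu(x_I = \alpha) \ge (2/m)^{|I|}$ for some~$\alpha \in [m]^I$ (the empty set qualifies). Since~$\nu(x_I = \alpha) \le 2^d m^{-|I|}$, we have~$|I| \le d$. By maximality of~$I$, the distribution~$\nu$ conditioned on~$x_I = \alpha$ is spread with core~$\alpha$.
\end{proof}

Repeating this argument writes a bounded nonnegative function as an element of~$\cK$ plus a small remainder. Here we cannot afford any remainder. We avoid it by reweighting the rows, somewhat as J.~Forster~\cite{Forster} rescales vectors to dispense with a margin in sign rank lower bounds.

\begin{lemma}
\label{lem:rows}
For any functions~$a_1, \dots, a_K : X \to \R_{\ge 0}$ with~$K \le 2^d$, there is a probability distribution~$\lambda$ on~$X$ such that all pointwise products~$\lambda a_1, \dots, \lambda a_K$ belong to~$\cK$.
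\end{lemma}

\begin{proof}
As~$\lambda$ varies, the tuples~$(\lambda a_1, \dots, \lambda a_K)$ form a polytope. Suppose that it misses the closed convex cone~$\cK^K$. A separating hyperplane then provides~$f_1, \dots, f_K \in \R^X$ such that
\[
\sum_{x \in X} f_k(x) \, \nu(x) \ge 0 \quad \text{for all } k \text{ and } \nu \in \cK, \qquad\text{and}\qquad \sum_{k=1}^K a_k(x) \, f_k(x) < 0 \quad \text{for all } x \in X.
\]
By the second condition, the $K$ sets~$Z_k := \set{x \in X}{f_k(x) < 0}$ cover~$X$. One of them has at least~$2^{-d}|X|$ elements, so it supports a spread distribution by Lemma~\ref{lem:dense}. This contradicts the first condition.
\end{proof}

\subsection{Selecting the columns}

For a core~$\alpha \in [m]^I$, let
\[
Y_\alpha := \set{y \in Y}{\mu_I(y_\alpha) \ne 0}.
\]
Since~$\mu_I$ has mean~$1$, it is non-zero at some point of~$\{\pm 1\}^I$, so~$|Y_\alpha| \ge 2^{-d} |Y|$. The next lemma is a variant of the uniformity lemmas of~\cite{GLMWZ, GPW, KMR}. We use Bonami's hypercontractive inequality~\cite[Chapters~9 and~10]{ODonnell}: for a real~$q \ge 2$ and a multilinear polynomial~${\Psi = \sum_Q c_Q \prod_{j \in Q} y_j}$ in independent uniform signs,
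\begin{equation}
\label{eq:Bonami}
\big( \E \, |\Psi|^q \big)^{2/q} \le \sum_Q (q-1)^{|Q|} c_Q^2 .
\end{equation}

\begin{lemma}
\label{lem:columns}
If~$\nu$ is spread with core~$\alpha$, then~$\E_{x \sim \nu} [\mu(y_x)] \ge 1/2$ for all columns~$y \in Y_\alpha$, with at most~$2^{-n^2/160} \, |Y|$ exceptions.
\end{lemma}

\begin{proof}
Let~$\alpha \in [m]^I$. Fix the entries~$y_{i,j}$ with~$i \in I$, in such a way that~$\zeta := y_\alpha$ satisfies~$\mu_I(\zeta) \ne 0$. Expand the restriction of~$\mu$ to the subcube~$z_I = \zeta$ as~$\sum_{J \subseteq [n] \ssm I} \gamma_J \chi_J$. By Lemma~\ref{lem:mu}, we have~$\gamma_\varnothing = \mu_I(\zeta) \ge 1$. We claim that
\[
|\gamma_J| \le 2^{|J|} \gamma_\varnothing \qquad \text{for all } J.
\]
If~$|J| \le d$, then~$\gamma_J$ and~$\gamma_\varnothing$ are the averages of~$\mu_{I \cup J} \chi_J$ and of~$\mu_{I \cup J} \ge 0$ on the subcube, so~$|\gamma_J| \le \gamma_\varnothing$. If~$|J| > d$, we use that~$\gamma_J$ is a signed sum of~$2^{|I|} \le 2^{|J|}$ coefficients of~$\mu$. This proves the claim.

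We now have~$\E_{x \sim \nu} [\mu(y_x)] = \gamma_\varnothing \big( 1 + \Psi(y) \big)$, where
\[
\Psi(y) := \sum_{\varnothing \ne J \subseteq [n] \ssm I} \; \sum_{\beta \in [m]^J} \frac{\gamma_J}{\gamma_\varnothing} \, \nu(x_J = \beta) \prod_{i \in J} y_{i,\beta_i}
\]
is a multilinear polynomial in the remaining entries of~$y$. Distinct pairs~$(J,\beta)$ give distinct monomials, and~$\sum_\beta \nu(x_J = \beta)^2 \le (2/m)^{|J|}$. For~$q := n^2/160$, Inequality~\eqref{eq:Bonami} thus yields
\[
\big( \E \, |\Psi|^q \big)^{2/q} \le \sum_{J \ne \varnothing} \Big( \frac{8q}{m} \Big)^{|J|} \le \Big( 1 + \frac{1}{20n} \Big)^n - 1 \le \frac{1}{16}.
\]
By Markov's inequality, $|\Psi| > 1/2$ with probability at most~$2^{-q}$. The lemma follows by summing over the choices of the fixed entries.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:identity}}

Let~$T := \sum_e \rk U_e$, and assume for contradiction that~${K + T \le 2^d}$. We restrict~\eqref{eq:identity} to the pairs~$(A_x, C_y)$, and write~$a_k(x)$ and~$b_k(y)$ for~$a_k(A_x)$ and~$b_k(C_y)$.

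\medskip
\noindent\emph{The right hand side.}
It equals~$\sum_e \one_{e \in A_x} \one_{e \notin C_y} U_e(A_x,C_y)$. If an equation~$e$ occurs in some~$A_x$, its three unknowns determine the vertex~$w$ to which it is attached. Whenever~$e \in A_x \ssm C_y$, we then have~$\mu_{\partial\{w\}}(y_x) = 0$ by Lemma~\ref{lem:mu}\,(ii). Splitting each~$U_e$ into rank one matrices and using~$d \ge 3$, we see that the right hand side is a sum of at most~$T$ null terms.

\medskip
\noindent\emph{The left hand side.}
Choose~$\lambda$ as in Lemma~\ref{lem:rows}, and write
\[
\lambda a_k = \sum_{\alpha \, : \, (k,\alpha) \in \Omega} c_{k,\alpha} \, \nu_{k,\alpha},
\]
where~$c_{k,\alpha} > 0$, the distribution~$\nu_{k,\alpha}$ is spread with core~$\alpha$, and the index set~$\Omega$ has at most~$K 2^n m^d$ elements. After multiplication by~$\lambda(x)$, the left hand side is~$\sum_{(k,\alpha) \in \Omega} c_{k,\alpha} \, \nu_{k,\alpha}(x) \, b_k(y)$.

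If~$\alpha \in [m]^I$ and~$\nu_{k,\alpha}(x) \ne 0$, then~$\mu_I(y_x) = \mu_I(y_\alpha)$. Hence~$c_{k,\alpha} \, \nu_{k,\alpha}(x) \, b_k(y) \one_{y \notin Y_\alpha}$ is a null term. We move all these terms to the right hand side. Setting~$b_{k,\alpha}(y) := c_{k,\alpha} \, b_k(y) \one_{y \in Y_\alpha} \ge 0$, we obtain that
\[
F_0(x,y) := \sum_{(k,\alpha) \in \Omega} \nu_{k,\alpha}(x) \, b_{k,\alpha}(y)
\]
is a sum of~$R \le T + |\Omega| \le 4^n m^d$ null terms.

\medskip
\noindent\emph{Normalization of the columns.}
Let~$s(y) := \sum_{(k,\alpha) \in \Omega} b_{k,\alpha}(y)$. Since~$a_1$ is positive, $\lambda a_1$ is not zero, so~$(1,\alpha) \in \Omega$ for some core~$\alpha$. Since~$b_1$ is positive, $s$ is positive on~$Y_\alpha$. Let~$Y^*$ be the set of columns~$y$ with~$s(y) > 0$ which are not exceptions in Lemma~\ref{lem:columns} for any of the distributions~$\nu_{k,\alpha}$. As~$|\Omega| = 2^{O(n \log n)}$, we have for large~$n$
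\[
|Y^*| / |Y| \ge 2^{-d} - |\Omega| \, 2^{-n^2/160} \ge 2^{-d-1}.
\]
Define~$F(x,y) := m^n F_0(x,y) / s(y)$ for~$y \in Y^*$, and~$F(x,y) := 0$ otherwise. This matrix is again a sum of~$R$ null terms.

\medskip
\noindent\emph{Conclusion.}
Fix~$y \in Y^*$. The column~$m^{-n} F(\cdot,y)$ is a convex combination of distributions~$\nu_{k,\alpha}$ such that~$y \in Y_\alpha$. This has two consequences. First, $\E_x [ \mu(y_x) F(x,y) ] \ge 1/2$ by the definition of~$Y^*$. Second, a spread distribution with core in~$[m]^I$ has all its values at most~$(2/m)^{n-|I|}$, so~$0 \le F(x,y) \le 2^n m^d$. Since~$\E_x [F(x,y)] = 1$, this gives~$\E_x [ F(x,y)^2 ] \le 2^n m^d$. Averaging over~$y$, we get
\[
\Lambda(F) \ge 2^{-d-2} \qquad\text{and}\qquad \E_{x,y} \big[ F(x,y)^2 \big] \le 2^n m^d.
\]
Lemma~\ref{lem:null} now implies
\[
4^{-d-2} \le 8^n \cdot 4^n m^d \cdot m^{-3d} \cdot 2^n m^d = 64^n \, m^{-d}.
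\]
This is false for large~$n$, because~$m^d = n^{3 \lfloor n/150 \rfloor}$. Therefore~$K + T > 2^d \ge 2^{v^{1/4}/160}$. \qed

\subsection{Back to polytopes and linear programs}

Each proof below exhibits an identity of the form~\eqref{eq:identity} with~$\rk U_e \le 1$ for all~$e$. Since~$N = O(v^3)$, additive losses of order~$N$ are absorbed by passing from the constant~$160$ to~$200$.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
By~\eqref{eq:nerve}, the facets labeled by the singletons in a realization of the nested complex satisfy the hypothesis of the second statement, so it suffices to prove the latter. For each~$e$, choose an affine function~$\ell_e$ which is nonnegative on~$P$ and whose zero set in~$P$ is~$P_e$. For~$C \in \cC_v$, choose a point~$p_C \in P$ lying on all faces~$P_e$ with~$e \in C$. For~$A \in \cA_v$, the function~$\sum_{e \in A} \ell_e$ does not vanish on~$P$, so its minimum~$\varepsilon(A)$ on~$P$ is positive. Lemma~\ref{lem:Yannakakis} gives numbers~$a_k(A) \ge 0$ with
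\[
\varepsilon(A) \cdot 1 + \sum_{k=1}^{\xc(P)} a_k(A) \, b_k(p_C) = \sum_{e \in A} \ell_e(p_C) = \sum_{e \in A \ssm C} \ell_e(p_C).
\]
Theorem~\ref{theo:identity} shows that~$\xc(P) + 1 + N > 2^{v^{1/4}/160}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:MLP}]
For~(ii), add the constant matrix~$\varepsilon$ to a nonnegative factorization, and take~$U_e = 1$.

For~(i), consider first a maximization program~$\varphi$ of size~$K$. Let~$\omega_A$ be an optimal solution for the input~$\one_A$, with slack vector~$\tau_A := b + M \one_A - L \omega_A \ge 0$. Let~$\pi_C \ge 0$ be an optimal dual solution for the input~$\one_C$, so that~$\pi_C^\top L = c^\top$ and~$\pi_C^\top (b + M \one_C) = \varphi(\one_C)$. Then
\[
\varphi(\one_A) - \varphi(\one_C) + \pi_C^\top \tau_A = \pi_C^\top M (\one_A - \one_C).
\]
With~$\theta := \max_{C \in \cC_v} \varphi(\one_C)$, this can be written as
\[
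\big( \varphi(\one_A) - \theta \big) + \big( \theta - \varphi(\one_C) \big) + \pi_C^\top \tau_A + \sum_{e \in \ground_v} \one_{e \notin A} \one_{e \in C} (\pi_C^\top M)_e = \sum_{e \in A \ssm C} (\pi_C^\top M)_e .
\]
The left hand side is a sum of~$K + N + 2$ products of a nonnegative function of~$A$ with a nonnegative function of~$C$, and the first one is positive. Thus Theorem~\ref{theo:identity} applies. For a minimization program, take an optimal solution for~$\one_C$, with slack vector~$\tau_C \ge 0$, and an optimal dual solution~$\pi_A$ for~$\one_A$. Then~$\varphi(\one_A) - \varphi(\one_C) + \pi_A^\top \tau_C = \pi_A^\top M (\one_A - \one_C)$, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:induced}]
Let~$P$ be the polar polytope and~$P_e$ be its facet corresponding to the vertex~$e$. Theorem~\ref{theo:main} applies, and~$\xc(P)$ is at most the number of facets of~$P$.
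\end{proof}

\section{Minkowski sums over walks}
\label{sec:walks}

It remains to prove Theorem~\ref{theo:upper}. The removahedra of~\cite{Pilaud} have one summand for each pair of elements, given by the path joining them. A general hypergraph may have exponentially many paths. We sum over all walks instead, as these satisfy a short recursion. We rely on the following result.

\begin{theorem}[{\cite[Section~4]{Pilaud}}]
\label{theo:generating}
Let~$\mathsf{D}$ be a subset of a connected building set~$\building$ such that, for any~$B \in \building$ and~$s,t \in B$, some~$D \in \mathsf{D}$ satisfies~$\{s,t\} \subseteq D \subseteq B$. Then for any positive weights~$(y_D)_{D \in \mathsf{D}}$, the normal fan of~$\sum_{D \in \mathsf{D}} y_D \simplex_D$ is the nested fan of~$\building$.
\end{theorem}

Let~$\building$ be the building closure of~$\hyper$. A \defn{walk} of length~$k$ from~$s_0$ is a sequence~$(s_0, H_1, s_1, \dots, H_k, s_k)$ with~$H_i \in \hyper$ and~$s_{i-1}, s_i \in H_i$ for all~$i$. Its \defn{trace} is~$H_1 \cup \dots \cup H_k$. Let~$P$ be the Minkowski sum, over all walks of length~$N$, of the simplices~$\simplex_D$ of their traces~$D$.

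\begin{lemma}
\label{lem:walks}
The normal fan of~$P$ is the nested fan of~$\building$.
\end{lemma}

\begin{proof}
The trace of a walk of positive length is a block. Call a non-empty set~$B$ linked if any two of its elements are joined by a walk with trace in~$B$. The linked sets form a building set containing~$\hyper$, so all blocks are linked. A shortest walk joining~$s$ to~$t$ inside a block has length less than~$N$, and we can extend it to length~$N$ using the hyperedge~$\{t\}$. Hence Theorem~\ref{theo:generating} applies.
\end{proof}

The last step turns a recursion into an extension, in the spirit of~\cite{MartinRardinCampbell}.

\begin{proof}[Proof of Theorem~\ref{theo:upper}]
Fix~$c \in \R^\ground$. For~$s,r \in \ground$, let~$h_k(s,r)$ be the sum of~$\max \set{c_j}{j \in D \cup \{r\}}$ over all walks of length~$k$ from~$s$, where~$D$ is the trace of the walk. The maximum of~$c^\top p$ over~$p \in P$ is~$h(c) := \sum_s h_N(s,s)$. Observe that~$c_r \le c_{r'}$ implies~$h_k(s,r) \le h_k(s,r')$ for all~$s$. Splitting off the first step of a walk, we therefore get
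\[
h_0(s,r) = c_r \qquad\text{and}\qquad h_k(s,r) = \sum_{H \in \hyper, \; s \in H} \;\; \max_{j \in H \cup \{r\}} \; \sum_{t \in H} h_{k-1}(t,j).
\]
For each~$(k,H,r) \in [N] \times \hyper \times \ground$, replace this maximum by a new variable, constrained to be at least each of its at most~$|H|+1$ arguments. Since the recursion is monotone, we obtain a linear program
\[
h(c) = \min \set{g^\top \omega}{L \omega \ge M c}
\]
with at most~$N^2 \sum_{H \in \hyper} (|H|+1)$ inequalities, where~$g$, $L$ and~$M$ do not depend on~$c$. By duality, $h(c) = \max \set{c^\top M^\top \pi}{\pi \ge 0, \; L^\top \pi = g}$ for all~$c$. Thus~$P$ is the image under~$M^\top$ of the polyhedron~$\set{\pi \ge 0}{L^\top \pi = g}$. Together with Lemma~\ref{lem:walks}, this proves the theorem.
\end{proof}

\end{document}
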